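\documentclass[11pt,reqno]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\let\Re=\undefined\DeclareMathOperator{\Re}{Re}
\let\Im=\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\jp}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\title[The Zakharov system in the plane]{Scattering for the Zakharov system in two space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Cauchy problem for the Zakharov system in the plane, with smooth, localized data of finite energy. We prove that if the Schr\"odinger datum is small, then the solution decays and scatters to a pair of free waves. The acoustic data may be arbitrarily large, and no symmetry is assumed. We also show that smallness in unweighted Sobolev spaces does not imply scattering.
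\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

This paper concerns the long-time behavior of solutions to the Zakharov system in two space dimensions:
\begin{equation}\label{zak}
\begin{cases}
(i\partial_t+\tfrac12\Delta)u=nu,\\
(\partial_t^2-\Delta)n=\Delta|u|^2,\\
(u,n,\partial_tn)(0)=(u_0,n_0,\nabla\cdot v_0).
\end{cases}
\end{equation}
Here $u:\R_t\times\R^2_x\to\C$ and $n:\R_t\times\R^2_x\to\R$. The system was introduced in \cite{Zakharov} to describe the interaction of Langmuir waves with ion sound in a plasma; the physical constants have been removed by scaling. We measure the data in the norms
\[
\|h\|_{\Sigma^j}:=\|\jp{x}^jh\|_{H^j(\R^2)}.
\]
We will show that solutions scatter whenever $u_0$ is small in such a norm.

Scattering for small solutions is known in higher dimensions. In three dimensions, Hani, Pusateri, and Shatah \cite{HPS} proved it for localized data. Guo and Nakanishi \cite{GN} proved it for radial data in the energy space, and radial symmetry was relaxed to angular regularity in \cite{GLNW}. Wave operators had been constructed earlier \cite{OT2,GV}. For four dimensions, see \cite{BGHN}.

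In two dimensions, finite energy solutions with small $\|u_0\|_{L^2}$ are global \cite{AA,BC}, while large solutions can blow up \cite{GM}. Much less is known about asymptotics. Ginibre and Velo \cite{GV} constructed wave operators in the special case that the asymptotic acoustic wave is zero. To our knowledge, scattering for the Cauchy problem has remained open, even when all of the data are small and radial. One obstacle is slow decay: a free acoustic wave has size $t^{-1/2}$, and for free waves $\|nu\|_{L^2}$ is in general of size $t^{-1}$. A second obstacle is that Schr\"odinger waves of unit speed travel along the sound cone $|x|=t$, where $n$ is largest. The latter does not occur for the Klein--Gordon--Zakharov system, whose small solutions in the plane are studied in \cite{Dong}, for example.

We prove the following.

\begin{theorem}[Scattering]\label{thm:main}
Let $0<\alpha\le\frac1{100}$. There is an integer $N_0=N_0(\alpha)$ with the following property. For every $M\geq1$ there exist $\eps_0>0$ and $C>0$ such that if $u_0,n_0,v_0$ are Schwartz functions with
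\[
\|n_0\|_{\Sigma^{N_0}}+\|v_0\|_{\Sigma^{N_0}}\le M,\qquad \eps:=\|u_0\|_{\Sigma^{N_0}}\le\eps_0,
\]
then the solution to \eqref{zak} exists for all $t\geq 0$, and for $t\geq1$ it obeys
\begin{equation}\label{main-decay}
|u(t,x)|\le \frac{C\eps}{t}\min\Big\{\Big(\frac t{|x|}\Big)^{\frac14},\,t^{2\alpha}\Big\},\quad
\|n(t)\|_{L^\infty}\le Ct^{-\frac12},\quad
\|(x+it\nabla)u(t)\|_{L^2}\le C\eps t^\alpha .
\end{equation}
Moreover, there exist $u_+\in H^2$ and a solution $n_+$ to the free wave equation such that
\begin{align}
\|u(t)-e^{it\Delta/2}u_+\|_{H^2}&\le C\eps t^{-\frac12+5\alpha},\label{scat-u}\\
\|(n-n_+)(t)\|_{H^1}+\big\||\nabla|^{-1}\partial_t(n-n_+)(t)\big\|_{H^1}&\le C\eps^2t^{-1+3\alpha}.\label{scat-n}
\end{align}
\end{theorem}

The weights cannot be dropped from the hypotheses, because there are small solitary waves moving at nearly the speed of sound.

\begin{theorem}[Small traveling waves]\label{thm:tw}
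For all $s\geq1$ and $\eps>0$ there exist $c\in(0,1)$ and a global solution to \eqref{zak} with $u_0\neq0$ such that
\[
\|u_0\|_{H^s}+\|n_0\|_{H^s}+\|v_0\|_{H^s}<\eps\quad\text{and}\quad |u(t,x)|=|u_0(x_1-ct,x_2)|.
\]
In particular, $e^{-it\Delta/2}u(t)$ does not converge in $L^2$ as $t\to\infty$.
\end{theorem}

\begin{remarks}\text{ }
\begin{itemize}
\item A Schwartz function belongs to $\dot H^{-1}(\R^2)$ exactly when it is the divergence of a Schwartz vector field. Thus the form of $\partial_tn(0)$ in \eqref{zak} says only that the energy is finite. If $\int\partial_tn(0)\,dx\neq0$, the free acoustic wave is a long-range potential of size $t^{-1}$ inside the cone. We do not treat that case.
\item The rate for $n$ in \eqref{main-decay} is the linear one. The same is true for $u$ in every region $|x|\geq ct$, and in $L^p$ for $2\le p<8$. We do not remove the small loss near $x=0$.
\item By time reversal, Theorem~\ref{thm:main} also describes the limit $t\to-\infty$.
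\end{itemize}
\end{remarks}

\subsection{Strategy of the proof of Theorem~\ref{thm:main}}\label{sec:strategy}
We rely on the following local result.

\begin{theorem}[Ozawa--Tsutsumi \cite{OT1}]\label{thm:lwp}
For $(u,n,\partial_tn)(0)\in H^2\times H^1\times L^2$, the Zakharov system has a unique local solution that is continuous in this space, on a time interval depending only on the norm of the data. Higher Sobolev regularity persists on that interval.
\end{theorem}

Schwartz data give Schwartz solutions. Indeed, $u$ solves a linear Schr\"odinger equation whose potential is bounded together with all of its derivatives, and then $n$ solves a wave equation with a Schwartz source.

Let $J=x+it\nabla$, $\Omega=x_1\partial_2-x_2\partial_1$, and $f(t)=e^{-it\Delta/2}u(t)$. The letter $Z$ denotes an operator $\partial_x^\beta\Omega^l$, of order $|Z|=|\beta|+l$, and we write
\[
\|h\|_{[j]}:=\sum_{|Z|\le j}\|Zh\|_{L^2}.
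\]
We fix an integer $k\geq360/\alpha$, take $N_0=2k+10$, and define
\[
X(T):=\sup_{0\le t\le T}\Big\{\jp t^{-\alpha}\|(1-\Delta)u\|_{[2k]}+\jp t^{-\alpha}\|(1-\Delta)Ju\|_{[k]}+\jp t^{-3}\|Ju\|_{[2k]}\Big\}.
\]
The last term serves only for interpolation. In the next two propositions, $(u,n)$ is a Schwartz solution on $[0,T_*]$, the numbers $M$ and $\eps$ measure its data as in Theorem~\ref{thm:main}, and
\begin{equation}\label{boot}
\delta:=X(T_*)\le1.
\end{equation}

\begin{proposition}\label{prop:decay}
For $1\le t\le t'\le T_*$ we have, with constants depending only on $\alpha$ and $M$,
\begin{gather}
|u(t,x)|\lesssim\delta t^{-1}\min\{(t/|x|)^{\frac14},t^{2\alpha}\},\qquad \|n(t)\|_{L^\infty}\lesssim t^{-\frac12},\label{pd1}\\
\|f(t')-f(t)\|_{H^2}\lesssim\delta t^{-\frac12+5\alpha},\qquad \|\nabla|u(t)|^2\|_{H^1}\lesssim\delta^2t^{-2+3\alpha}.\label{pd2}
\end{gather}
\end{proposition}

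\begin{proposition}\label{prop:X}
There is $C=C(\alpha,M)$, and for each $T_0\geq1$ there is $C_0=C_0(\alpha,M,T_0)$, such that
\[
\delta\le C_0\eps+C\big(T_0^{-\alpha/8}\delta+\delta^3\big).
\]
\end{proposition}

Our starting point is the work of Murphy and Pusateri \cite{MP} on cubic Schr\"odinger equations on the line without gauge invariance. For those equations, the space-time resonances (in the sense of \cite{GMS}) lie at zero frequency, where the phases vanish to second order. Murphy and Pusateri estimate $Ju$ by cutting at frequency $t^{-1/2}$. They use volume bounds below the cutoff. Above it they integrate by parts and regard the resulting singular multipliers as antiderivatives. This yields almost global existence; see \cite{Liu} for a recent almost global result for quadratic equations in the plane.

The product $nu$ has a resonance of the same kind. If $\eta$ is the acoustic frequency, the phase is $\frac12|\xi|^2-\frac12|\xi-\eta|^2\mp|\eta|$, and it equals $\frac12|\eta|^2$ at its critical points in $\eta$. We perform the integrations by parts in physical space, replacing $Ju$ with
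\begin{equation}\label{def-Y}
Y=Ju-itAu,\qquad A=\nabla\vp-\nabla\Delta^{-1}P_{>t^{-1/2}}|\nabla\vp|^2,\qquad \Delta\vp=2n.
\end{equation}
The antiderivative $\nabla\vp$ removes the term $itu\nabla n$ from the equation for $Ju$, at the cost of a cubic term $tu\nabla|\nabla\vp|^2$ that is still too large. We split this term at frequency $t^{-1/2}$ as in \cite{MP}, and the second part of $A$ removes its high frequencies. Since $|\nabla\vp|^2$ is concentrated near a circle of radius $t$ and is regular in the angle, it obeys one-dimensional volume bounds. These gain nearly a factor $t^{-1/4}$ on both sides of the cutoff, which is what permits a global result.

Several other ingredients have precedents. Formula \eqref{def-Y} is a time-dependent, approximate Darboux transformation; for static potentials, see \cite{LS} for the use of such transformations and \cite{CGV} for modifications of $J$. We use Klainerman's rotation and scaling fields \cite{Klainerman}. Writing $n$ as a Laplacian is familiar from the Klein--Gordon--Zakharov system \cite{Dong}, and the null structure of $\nabla|u|^2$ was exploited in \cite{HPS}. We avoid a loss of derivatives by differentiating once in time, as in \cite{OT1}. Pointwise decay is obtained by integrating along rays, in the spirit of \cite{HN,IT}.

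\begin{proof}[Proof of Theorem~\ref{thm:main}]
With $C$ as in Proposition~\ref{prop:X}, fix $T_0\geq1$ and $\delta_0\in(0,1]$ so that $CT_0^{-\alpha/8}\le\frac14$ and $C\delta_0^2\le\frac14$. Then $X(T)\le\delta_0$ implies $X(T)\le2C_0\eps$. The function $X$ is continuous and $X(0)\lesssim\eps$. Hence, if $\eps_0$ is small, $X(T)\le 2C_0\eps$ throughout the lifespan. By the energy inequality for the wave equation, $(n,\partial_tn)$ then stays bounded in $H^1\times L^2$ on bounded time intervals. Theorem~\ref{thm:lwp} shows that the solution is global.

The bound on $X$ and Proposition~\ref{prop:decay} now give \eqref{main-decay} and \eqref{scat-u}, with $u_+=\lim f(t)$. Finally,
\[
(\partial_t+i|\nabla|)(n+i|\nabla|^{-1}\partial_tn)=-i|\nabla||u|^2,
\]
so \eqref{scat-n} follows by integrating the second bound in \eqref{pd2} over $[t,\infty)$.
\end{proof}

Section~\ref{sec:prelim} contains the linear estimates. Propositions~\ref{prop:decay} and \ref{prop:X} are proved in Sections~\ref{sec:decay} and \ref{sec:X}, respectively, and Theorem~\ref{thm:tw} is proved in Section~\ref{sec:tw}. Appendix~\ref{app} contains a trace estimate for Schr\"odinger waves on cones.

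\section{Notation and linear estimates}\label{sec:prelim}

Implicit constants may depend on $\alpha$ and $M$, but never on $\eps$, $\delta$, $T_0$, or $T_*$. We write
\begin{gather*}
\partial=(\partial_t,\nabla),\qquad\Box=\partial_t^2-\Delta,\qquad S=t\partial_t+x\cdot\nabla,\qquad\rho=|u|^2,\\
\omega=(t/|x|)^{\frac14},\qquad L=\log(2+t),\qquad I_T=[T,2T]\cap[0,T_*]\quad(T\geq1).
\end{gather*}
Fix a smooth radial function $\chi$ that equals one on the unit disc and vanishes outside the disc of radius two. For $N>0$, let $P_{\le N}$ have symbol $\chi(\xi/N)$, and put $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$. Sums over $N$ are dyadic. The letter $\cR$ stands for various Fourier multipliers whose symbols are homogeneous of degree zero and smooth away from the origin.

\subsection{Vector fields}
The operators $Z$ commute with radial Fourier multipliers. Any product of $j$ of the fields $\partial_1,\partial_2,\Omega$ is a linear combination of operators $Z$ with $|Z|\le j$. Moving $Z$ past a component of $\nabla$ or $J$, or past $\cR$, produces terms of the same form and of no higher order. In the case of $J$, it also produces lower order terms without $J$. We use these facts without comment.

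Since $\Omega$ commutes with $\Delta$, we have $\|h\|_{[j]}\sim\|(1-\Delta-\Omega^2)^{j/2}h\|_{L^2}$. These norms therefore obey the usual interpolation inequalities.

The letter $\Gamma$ denotes either $Z$ or $\partial_tZ$, and in both cases we set $|\Gamma|=|Z|$. We abbreviate $\|h\|+\|\Omega h\|$ by $\|\Omega^{\le1}h\|$.

\subsection{Volume bounds}
Angular regularity improves Bernstein's inequalities as follows.

\begin{lemma}\label{lem:bern}
Let $0\le a\le\frac12$. If $\hat h$ is supported in $|\xi|\lesssim N$, then
\begin{equation}\label{bern1}
\||x|^ah\|_{L^\infty}\lesssim N^{1-a}\|\Omega^{\le1}h\|_{L^2}.
\end{equation}
For arbitrary $g$ and $h$,
\begin{align}
\|P_{\le N}(gh)\|_{L^2}&\lesssim N^{\frac12}\||x|^{-a}\Omega^{\le1}g\|_{L^2}\||x|^{a-\frac12}h\|_{L^2},\label{bern2}\\
\|P_N(gh)\|_{L^\infty}&\lesssim N\||x|^{-\frac12}\Omega^{\le1}g\|_{L^2}\||x|^{-\frac12}\Omega^{\le1}h\|_{L^2}.\label{bern3}
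\end{align}
\end{lemma}

\begin{proof}
In polar coordinates, integration from $r$ to $\infty$ gives
\begin{equation}\label{strauss}
r\|h(r,\cdot)\|_{L^2_\theta}^2\le2\|h\|_{L^2}\|\nabla h\|_{L^2}.
\end{equation}
Together with Sobolev embedding on the circle, this proves \eqref{bern1} for $a=\frac12$. The case $a=0$ is Bernstein's inequality, and the remaining cases are geometric means of these two.

For \eqref{bern2}, pair $gh$ with $P_{\le N}\psi$, where $\|\psi\|_{L^2}=1$. By \eqref{strauss}, the result is at most a constant times
\[
N^{\frac12}\int_0^\infty r^{-\frac12}\|g(r,\cdot)\|_{L^\infty_\theta}\|h(r,\cdot)\|_{L^2_\theta}\,r\,dr,
\]
and we apply Cauchy--Schwarz.

The kernel of $P_N$ is $O(N^2\jp{Nx}^{-3})$, and a circle meets a disc of radius $D$ in a set of length $O(D)$. Thus the integral of the modulus of the kernel over any circle is $O(N)$. It follows that $|P_N(gh)|\lesssim N\int_0^\infty\|g\|_{L^\infty_\theta}\|h\|_{L^\infty_\theta}\,dr$, which gives \eqref{bern3}.
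\end{proof}

\subsection{The wave equation}
We need one estimate away from the cone and one near $x=0$.

\begin{lemma}\label{lem:cone}
For $\tau\geq0$ and $D>0$,
\[
\|\cR e^{\pm i\tau|\nabla|}h\|_{L^2(||x|-\tau|\geq D)}\lesssim D^{-1}\big(\|h\|_{L^1}+\|xh\|_{L^2}\big).
\]
\end{lemma}

\begin{proof}
The part of $h$ in $|x|\geq D/2$ is handled by Plancherel. By stationary phase, the kernel $K_N$ of $P_N\cR e^{\pm i\tau|\nabla|}$ obeys the standard bound
\[
|K_N(x)|\lesssim N^2\jp{N\tau}^{-\frac12}\jp{N(|x|-\tau)}^{-4}.
\]
Its $L^2$ norm on $||x|-\tau|\geq D/2$ is therefore $O(N\jp{ND}^{-3})$. These bounds sum to $O(D^{-1})$, and Minkowski's inequality handles the rest of $h$.
\end{proof}

\begin{lemma}\label{lem:local}
For $T\geq1$, set
\[
\|g\|_{E_T}:=\sup_{t\in I_T}\|g(t)\|_{L^2}+\int_{I_T}\|\omega g(t)\|_{L^2}\,\frac{dt}t.
\]
Then $\|e^{\pm it|\nabla|}h\|_{E_T}\lesssim\|h\|_{L^2}$. Next, let $\Box\psi=G$ on $[0,T_*]$ with zero data, where
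\[
\|G(t)\|_{L^2}\le b\quad(t\le1),\qquad\|\omega^{-1}G(t)\|_{L^2}\le bt^{-1+\alpha}\quad(t\geq1).
\]
Then $\|\partial\psi\|_{E_T}\lesssim bT^\alpha$.
\end{lemma}

\begin{proof}
The trace inequality $\|\widehat{g\,d\sigma}\|_{L^2(|x|\le D)}\lesssim D^{1/2}\|g\|_{L^2(d\sigma)}$ for circles \cite{AH}, together with Plancherel in $t$, gives the local energy estimate
\[
\|e^{\pm it|\nabla|}h\|_{L^2_tL^2(|x|\le D)}\lesssim D^{\frac12}\|h\|_{L^2}.
\]
Interpolating with the $L_t^\infty L_x^2$ bound, we get $D^{1/3}\|h\|_{L^2}$ for the norm in $L_t^3L^2(|x|\le D)$. We sum over dyadic $D\le T$ and use $\omega\lesssim1$ for $|x|\geq T$ to obtain
\begin{equation}\label{L3}
\|\omega e^{\pm it|\nabla|}h\|_{L^3(I_T;L^2)}\lesssim T^{\frac13}\|h\|_{L^2}.
\end{equation}
The first claim follows by H\"older's inequality.

The components of $\partial\psi$ are sums of terms $\int_0^t\cR e^{\pm i(t-s)|\nabla|}G(s)\,ds$. By the dual of \eqref{L3}, any subinterval of $I_{T'}$ contributes at most a constant times
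\[
(T')^{\frac13}\|\omega^{-1}G\|_{L^{3/2}(I_{T'};L^2)}\lesssim b(T')^\alpha
\]
in $L^2$. Summation gives the $L^\infty_tL^2_x$ bound. It also shows that the integral over $[0,T]$ is a free wave of size $O(bT^\alpha)$, to which the first claim applies. For the integral over $[T,t]$ we use \eqref{L3}, its dual, and the Christ--Kiselev lemma \cite{CK}. This lemma states that an integral operator that is bounded from $L^p_tL_x^2$ to $L^q_tL_x^2$, with $p<q$, remains bounded when its kernel is restricted to $s<t$.
\end{proof}

\subsection{Schr\"odinger equations with potentials near the cone}
We call a bounded function $V$ on $[1,T_*]\times\R^2$ \emph{admissible} if $V=V_1+V_2$, where
\begin{equation}\label{adm}
\|\jp{t-|x|}^{\frac34}\Omega^{\le1}V_1(t)\|_{L^2}+t^{\frac12}\|V_2(t)\|_{L^2}\lesssim1.
\end{equation}
A matrix is admissible if its entries are.

\begin{lemma}\label{lem:smooth}
If $V$ is admissible, then
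\[
\||V|^{\frac12}e^{it\Delta/2}h\|_{L^4(I_T;L^2)}\lesssim T^{-\frac14}\|h\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Let $w=e^{it\Delta/2}h$. Both $V_2$ and the part of $V_1$ in $||x|-t|\geq T/2$ are $O(T^{-1/2})$ in $L^2_x$. For these terms we use H\"older's inequality and the Strichartz estimate $\|w\|_{L^4_{t,x}}\lesssim\|h\|_{L^2}$.

For the remaining part, let $\mu(t,y)=\int_{|x|=t+y}|w|^2\,d\sigma$. Sobolev embedding on circles, Cauchy--Schwarz, and \eqref{adm} give
\[
\int_{||x|-t|\le T/2}|V_1||w|^2\,dx\lesssim T^{-\frac12}\Big(\int_{|y|\le T/2}\jp y^{-\frac32}\mu(t,y)^2\,dy\Big)^{\frac12}.
\]
By Lemma~\ref{lem:trace}, the $L^2(I_T)$ norm of the right-hand side is $O(T^{-1/2}\|h\|_{L^2}^2)$.
\end{proof}

Commuting an equation with vector fields leads to a triangular system. The next lemma shows that such systems grow slowly even when their coefficients are large.

\begin{lemma}\label{lem:tri}
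Let $T_0\geq1$, and let the vector-valued functions $w_1,\dots,w_d\in C([T_0,T_*];L^2)$ solve
\[
(i\partial_t+\tfrac12\Delta)w_j=\sum_{l\le j}V_{jl}w_l+G_j,
\]
where all $V_{jl}$ are admissible and all $V_{jj}$ are Hermitian. Let $\sigma\in[\alpha,3]$, and suppose that $\|G\|_{L^1(I_T;L^2)}\le bT^\sigma$ for all $T\geq T_0$. Then
\[
\|w(t)\|_{L^2}\lesssim_d\big(\|w(T_0)\|_{L^2}+b\big)t^\sigma\quad\text{for}\quad T_0\le t\le T_*.
\]
\end{lemma}

\begin{proof}
Let $W=\sum|V_{jl}|$. We replace $w_j$ and $G_j$ by $\kappa^jw_j$ and $\kappa^jG_j$, where $\kappa\in(0,1]$ will be chosen below. The matrix of the new system is $O(W)$, and its non-Hermitian part is $O(\kappa W)$.

For an interval $I\subset I_T$ with left endpoint $t_0$, put
\[
Q(I)=\|w\|_{L^\infty(I;L^2)}+T^{\frac14}\|W^{\frac12}w\|_{L^4(I;L^2)}.
\]
Lemma~\ref{lem:smooth}, its dual, and the Christ--Kiselev lemma yield
\[
Q(I)\lesssim\|w(t_0)\|_{L^2}+\|G\|_{L^1(I;L^2)}+T^{-\frac14}\|W^{\frac12}w\|_{L^{4/3}(I;L^2)}.
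\]
The last term is at most $(|I|/T)^{1/2}Q(I)$. Splitting $I_T$ into a bounded number of short intervals, we obtain $Q(I_T)\lesssim a_1+a_2$ uniformly in $\kappa$, where $a_1=\|w(T)\|_{L^2}$ and $a_2=\|G\|_{L^1(I_T;L^2)}$.

The Hermitian part of the potential does not contribute to $\frac d{dt}\|w\|_{L^2}^2$. Since $\int_{I_T}\int W|w|^2\le Q(I_T)^2$, we find for $t\in I_T$ that
\[
\|w(t)\|_{L^2}^2\le a_1^2+C\kappa(a_1+a_2)^2+Ca_2(a_1+a_2).
\]
For small $\kappa$, this gives $\|w(t)\|_{L^2}\le2^{\alpha/2}a_1+C'a_2$. We conclude by iterating over $T=2^jT_0$.
\end{proof}

\section{Proof of Proposition~\ref{prop:decay}}\label{sec:decay}

We assume \eqref{boot} throughout this section and the next. We will prove the decay estimates with more than $k$ vector fields, as this is needed in Section~\ref{sec:X}.

\subsection{First bounds for $u$}
Since $90/k\le\alpha/4$, interpolation gives
\begin{equation}\label{u1}
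\|u\|_{[k+30]}+\|Ju\|_{[k+30]}\lesssim\delta\jp t^{\frac54\alpha}.
\end{equation}
The identity $J=e^{i|x|^2/2t}\,it\nabla\,e^{-i|x|^2/2t}$ and the Gagliardo--Nirenberg inequality imply
\[
\|h\|_{L^p}\lesssim t^{-1+\frac2p}\big(\|h\|_{L^2}+\|Jh\|_{L^2}\big),\qquad 2\le p<\infty.
\]
We take $p=8/\alpha$ and use $W^{1,p}\subset L^\infty$; for $t\le1$ we simply use $H^2\subset L^\infty$. This gives
\begin{equation}\label{u2}
\|Zu\|_{L^\infty}\lesssim\delta\jp t^{-1+\frac32\alpha},\qquad|Z|\le k+29.
\end{equation}
In particular,
\begin{equation}\label{rho1}
\|\rho\|_{[k+29]}+\|\bar uJu\|_{[k+29]}\lesssim\delta^2\jp t^{-1+3\alpha}.
\end{equation}

The definition of $J$ and the conservation law $\partial_t\rho+\nabla\cdot\Im(\bar u\nabla u)=0$ give
\begin{equation}\label{null}
t\nabla\rho=2\Im(\bar uJu),\qquad(S+2)\rho=\nabla\cdot\Re(\bar uJu).
\end{equation}
Writing $x=J-it\nabla$, we see from \eqref{u1} and \eqref{u2} that $\|xZu\|_{L^\infty}\lesssim\delta\jp t^{3\alpha/2}$ for $|Z|\le k+28$. We now use the first identity in \eqref{null} when $t\geq1$, and estimate directly when $t\le1$. For $|Z|\le k+25$ we obtain
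\begin{equation}\label{rho2}
\jp t\|Z\nabla\rho\|_{L^2}+\|Z\nabla\rho\|_{L^1}+\|xZ\nabla\rho\|_{L^2}\lesssim\delta^2\jp t^{-1+3\alpha}.
\end{equation}
This contains the second estimate in \eqref{pd2}.

\subsection{The acoustic potential}
Let $n^0$ be the free wave with data $(n_0,\nabla\cdot v_0)$. We set $\vp=\vp^0+\vp^1$, where
\[
\vp^0=2\Delta^{-1}n^0,\qquad\Box\vp^1=2\rho,\qquad(\vp^1,\partial_t\vp^1)(0)=0.
\]
Then $\Delta\vp=2n$. Only derivatives of $\vp^0$ will appear, and these have locally integrable Fourier transforms. Indeed, each component of $Z\partial\vp^0$ is a finite sum of terms
\begin{equation}\label{free}
e^{\pm it|\nabla|}|\nabla|^{-1}\cR h,
\end{equation}
where $h$ is a component of $Z'(n_0,v_0)$ and $|Z'|\le|Z|$.

Such a term need not belong to $L^2$. However, a computation in Fourier space shows that $S+1$ maps it to $e^{\pm it|\nabla|}|\nabla|^{-1}\cR\,\nabla\cdot(xh)$. Hence $\partial S\vp^0=(S+1)\partial\vp^0$ is a sum of free waves with $L^2$ data, and Lemma~\ref{lem:local} gives
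\begin{equation}\label{S0}
\|Z\partial S\vp^0\|_{E_T}\lesssim1,\qquad|Z|\le k+25.
\end{equation}
For the other part, $\Box S=(S+2)\Box$ and \eqref{null} give
\begin{equation}\label{S1}
\Box S\vp^1=2\nabla\cdot\Re(\bar uJu),\qquad(S\vp^1,\partial_tS\vp^1)(0)=0.
\end{equation}
By the energy inequality and \eqref{rho1}, we deduce that for $t\geq1$,
\begin{equation}\label{S2}
\|\partial S\vp\|_{[k+25]}\lesssim t^{3\alpha}.
\end{equation}

\begin{lemma}\label{lem:phi}
Let $1\le t\le T_*$ and $g=Z\partial\vp$ with $|Z|\le k+24$. Then
\begin{gather}
\|\jp{t-|x|}^{\frac34}\nabla g\|_{L^2}\lesssim1,\label{g1}\\
t^{\frac14}\|g\|_{L^4}+t^{\frac12}\|g\|_{L^\infty}+t^{\frac34}\|g\|_{L^\infty(|x|\le t/4)}\lesssim1.\label{g2}
\end{gather}
Furthermore, let $\ell=L+\int_0^t\|\rho(s)\|_{[|Z|]}\,ds$, so that $\ell\lesssim t^{3\alpha}$ by \eqref{rho1}. Then
\begin{equation}\label{g3}
g=g_1+g_2,\qquad\|g_1\|_{L^\infty}\lesssim t^{-1},\qquad\|g_2\|_{L^2}\lesssim\ell,
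\end{equation}
and for $a\in\{\frac14,\frac12\}$,
\begin{equation}\label{g4}
\||x|^{-a}g\|_{L^2(|x|\geq t/4)}\lesssim t^{-a}\ell,\qquad\||x|^{-a}g\|_{L^2}\lesssim t^{-a+3a\alpha}\ell.
\end{equation}
\end{lemma}

\begin{proof}
Except in the proof of \eqref{g2}, we allow $|Z|\le k+25$.

\emph{Proof of \eqref{g1}.} The function $\nabla g$ is a sum of terms
\[
\cR e^{\pm it|\nabla|}h\quad\text{and}\quad\int_0^t\cR e^{\pm i(t-s)|\nabla|}Z'\nabla\rho(s)\,ds,
\]
with $h$ as in \eqref{free} and $|Z'|\le|Z|$. By \eqref{rho2}, $\|\nabla g\|_{L^2}\lesssim1$. Now let $D\geq2$. If $||x|-t|\geq D$ and $s\le D/2$, then $||x|-(t-s)|\geq D/2$. We use Lemma~\ref{lem:cone} for such $s$ and Plancherel for larger $s$:
\begin{equation}\label{tail}
\|\nabla g\|_{L^2(||x|-t|\geq D)}\lesssim\frac1D\Big(1+\int_0^{D/2}\jp s^{-1+3\alpha}ds\Big)+\int_{D/2}^\infty s^{-2+3\alpha}ds\lesssim D^{-1+3\alpha}.
\end{equation}
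Summing over dyadic $D$ gives \eqref{g1}.

\emph{Proof of \eqref{g3} and \eqref{g4}.} Take $g_1=P_{\le1/t}Z\partial\vp^0$. The Fourier transform of \eqref{free} is $O(|\xi|^{-1})$. Thus volume bounds give
\[
\|g_1\|_{L^\infty}\lesssim t^{-1},\qquad\||\nabla|^ag_1\|_{L^2}\lesssim t^{-a},\qquad\|P_{>1/t}Z\partial\vp^0\|_{L^2}\lesssim L.
\]
Together with the energy inequality for $\vp^1$, this proves \eqref{g3}. The first part of \eqref{g4} follows by applying Hardy's inequality $\||x|^{-a}h\|_{L^2}\lesssim\||\nabla|^ah\|_{L^2}$ to $g_1$. Next, let $\zeta=\chi(4x/t)$. By \eqref{g3} and \eqref{tail},
\begin{equation}\label{inner}
\|\zeta g\|_{L^2}\lesssim\ell,\qquad\|\nabla(\zeta g)\|_{L^2}\lesssim t^{-1+3\alpha}.
\end{equation}
Hardy's inequality and interpolation now give the second part of \eqref{g4}.

\emph{Proof of \eqref{g2}.} From \eqref{inner} we get $\|\zeta g\|_{L^p}\lesssim t^{-1+2/p+3\alpha}$ for $2\le p<\infty$. We use this with $p=4$, and with $p=10$ for both $g$ and $\nabla g$. As $W^{1,10}\subset L^\infty$, this settles the region $|x|\le t/4$.

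For the complementary region, we claim that
\[
\|P_N\Omega^{\le1}g\|_{L^2}\lesssim\min\{N^{-3\alpha},N^{-1}\}.
\]
For $N\geq1$, this follows from \eqref{g1}. For $N\le1$, the terms \eqref{free} contribute $O(1)$. In the Duhamel integral for $\vp^1$, we use \eqref{rho1} for $s\le N^{-1}$ and \eqref{rho2} for $s\geq N^{-1}$, and each range contributes $O(N^{-3\alpha})$. This proves the claim. By \eqref{bern1}, for $p\in\{4,\infty\}$ we have
\[
\|P_Ng\|_{L^p(|x|\geq t/4)}\lesssim(N/t)^{\frac12-\frac1p}\min\{N^{-3\alpha},N^{-1}\},
\]
and we may sum in $N$.
\end{proof}

As $2n=\Delta\vp$, the bound for $n$ in \eqref{pd1} is contained in \eqref{g2}.

\subsection{Integration along rays}
We can now remove the loss in \eqref{u2} away from $x=0$.

\begin{lemma}\label{lem:sharp}
For $1\le t\le t'\le T_*$ and $|Z|\le k+20$,
\[
\|Zu(t)\|_{L^2}\lesssim\delta,\qquad|Zu|\lesssim\delta t^{-1}\omega,\qquad\|Zf(t')-Zf(t)\|_{L^2}\lesssim\delta t^{-\frac12+5\alpha}.
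\]
\end{lemma}

\begin{proof}
Define the unitary operator $(\cU h)(z)=te^{-it|z|^2/2}h(tz)$. It commutes with $\Omega$, and $\cU J=i\nabla_z\cU$. For $|Z|\le k+21$, the function $w=\cU Zu$ satisfies
\[
\big(i\partial_t+\tfrac1{2t^2}\Delta_z\big)w=\cU Z(nu),\qquad\|\nabla_zw\|_{L^2}\lesssim\delta t^{2\alpha}.
\]
Each term of $Z(nu)$ is a multiple of $(\nabla\cdot g)h$, with $g=\nabla Z_1\vp$ and $h=Z_2u$. We write
\[
it(\nabla\cdot g)h=J\cdot(gh)-g\cdot Jh.
\]
By \eqref{u1}, \eqref{u2}, \eqref{g2}, and \eqref{g3},
\[
\|gh\|_{L^2}\lesssim\delta t^{-1+5\alpha},\qquad\|g\cdot Jh\|_{L^2}\lesssim\delta t^{-\frac12+5\alpha}.
\]
Therefore $\|P_{\le\sqrt t}\,\cU Z(nu)\|_{L^2}\lesssim\delta t^{-3/2+5\alpha}$, where the projection acts in $z$.

Set $\gamma=P_{\le\sqrt t}\,w$. In $\partial_t\gamma$, the Laplacian and the derivative of the cutoff each contribute $O(t^{-3/2}\|\nabla_zw\|_{L^2})$ in $L^2$. Thus
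\begin{equation}\label{gam}
\|\partial_t\gamma\|_{L^2}\lesssim\delta t^{-\frac32+5\alpha},\qquad\|w-\gamma\|_{L^2}\lesssim\delta t^{-\frac12+2\alpha}.
\end{equation}
It follows that $\|w(t)\|_{L^2}\lesssim\delta$ and $\|w(t')-w(t)\|_{L^2}\lesssim\delta t^{-1/2+5\alpha}$. By the explicit formula for $e^{it\Delta/2}$, the function $iw$ is the unitary Fourier transform of $e^{i|x|^2/2t}Zf$. Moreover,
\[
\|(e^{i|x|^2/2t}-1)Zf\|_{L^2}\lesssim t^{-\frac12}\|xZf\|_{L^2}=t^{-\frac12}\|JZu\|_{L^2}.
\]
This proves the first and third claims.

If $|Z|\le k+20$, the bounds above also apply to $\Omega w$. Using \eqref{bern1} with $a=\frac14$, we get
\[
|z|^{\frac14}|\partial_t\gamma|\lesssim\delta t^{-\frac98+5\alpha},\qquad|z|^{\frac14}|\gamma(1)|\lesssim\delta,\qquad|z|^{\frac14}|w-\gamma|\lesssim\sum_{N\gtrsim\sqrt t}N^{-\frac14}\delta t^{2\alpha}\lesssim\delta.
\]
The first bound is integrable in $t$. Hence $|w|\lesssim\delta|z|^{-1/4}$, which is the second claim.
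\end{proof}

Lemma~\ref{lem:sharp} and \eqref{u2} complete the proof of Proposition~\ref{prop:decay}. We record two further consequences.

First, $\|\rho\|_{[k+20]}\lesssim\delta^2\jp t^{-1}$. To see this for $t\geq1$, estimate both factors pointwise on $|x|\le t$, and one factor pointwise and the other in $L^2$ on $|x|\geq t$. Consequently,
\begin{equation}\label{log}
\text{\eqref{g4} holds with $\ell$ replaced by $L$ whenever $|Z|\le k+20$.}
\end{equation}
Second, we may use the equation for $u$ and \eqref{g2} to include a time derivative:
\begin{equation}\label{Gu}
|\Gamma u|\lesssim\delta t^{-1}\min\{\omega,t^{2\alpha}\},\qquad|\Gamma|\le k+10,\quad t\geq1.
\end{equation}

\section{Proof of Proposition~\ref{prop:X}}\label{sec:X}

In this section, $C_0$ denotes constants that are allowed to depend on $T_0$. We must bound each of the three terms in the definition of $X$ by a constant multiple of
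\[
b:=C_0\eps+T_0^{-\alpha/8}\delta+\delta^3.
\]

\subsection{Bounded times}
By \eqref{boot} and the energy inequality, $\|n\|_{[2k]}+\|\partial n\|_{[2k]}\le C_0$ for $t\le\min\{T_0,T_*\}$. We apply $\Gamma$ to the equation for $u$, and $Z$ to the equation
\begin{equation}\label{Jeq}
(i\partial_t+\tfrac12\Delta)Ju=nJu+itu\nabla n.
\end{equation}
With at most $2k$ spatial fields in total, one factor in each product carries at most $k$ of them. We place that factor in $L^\infty$ by Sobolev embedding. The quantity
\[
y(t)=\sum_{|\Gamma|\le2k}\|\Gamma u\|_{L^2}+\|Ju\|_{[2k]}
\]
therefore obeys $y(t)\le y(0)+C_0\int_0^ty(s)\,ds$, with $y(0)\lesssim\eps$. Thus $y\le C_0\eps$. Solving the equation for $\Delta u$, we conclude that
\begin{equation}\label{short}
X(\min\{T_0,T_*\})\le C_0\eps.
\end{equation}
It remains to treat $T_0\le t\le T_*$.

\subsection{The norms of order $2k$}
We claim that for $|Z|\le2k$ and $T\geq1$,
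\begin{equation}\label{ntop}
\|Zn\|_{E_T}+\|\partial Zn\|_{E_T}\lesssim1+\delta^2T^\alpha.
\end{equation}
The free wave $n^0$ contributes $O(1)$. For the rest, we apply Lemma~\ref{lem:local} to $\psi=\nabla^jZ\vp^1$ with $j=1,2$. In each term of the source $2\nabla^jZ|u|^2$, one factor has order at most $k+1$ and is $O(\delta t^{-1}\omega)$ by \eqref{Gu}. The other is $O(\delta t^\alpha)$ in $L^2$ by \eqref{boot}. This proves \eqref{ntop}.

Let $w=(\Gamma u)_{|\Gamma|\le2k}$, ordered by the total number of derivatives. The function $(i\partial_t+\frac12\Delta)\Gamma u$ is a linear combination of terms $\Gamma_1n\,\Gamma_2u$. If $|\Gamma_1|\le k$, then $\Gamma_1n$ is admissible by Lemma~\ref{lem:phi}. These terms form a triangular system with the real potential $n$ on the diagonal.

We collect the other terms in $G$. In those terms $|\Gamma_2|\le k$, so \eqref{Gu} and \eqref{ntop} give, for $T,t\geq T_0$,
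\[
\|G\|_{L^1(I_T;L^2)}\lesssim\delta(1+\delta^2T^\alpha)\lesssim bT^\alpha,\qquad\|G(t)\|_{L^2}\lesssim\delta t^{-1+3\alpha}\lesssim b.
\]
By Lemma~\ref{lem:tri}, $\|w(t)\|_{L^2}\lesssim bt^\alpha$. Since $w$ contains $\partial_tZu$, the equation then yields
\begin{equation}\label{top1}
\|(1-\Delta)u(t)\|_{[2k]}\lesssim\|w(t)\|_{L^2}+\|G(t)\|_{L^2}\lesssim bt^\alpha.
\end{equation}

We argue in the same way for $(ZJu)_{|Z|\le2k}$, starting from \eqref{Jeq}. Now $G$ consists of $itZ(u\nabla n)$ and the terms $Z_1n\,Z_2Ju$ with $|Z_1|>k$. We estimate $n$ in $L^2$ by \eqref{ntop}, and the other factor in $L^\infty$ by \eqref{boot} and $H^2\subset L^\infty$. This gives $\|G(t)\|_{L^2}\lesssim\delta t^{1+2\alpha}$, so that $\|G\|_{L^1(I_T;L^2)}\lesssim bT^3$. Lemma~\ref{lem:tri} with $\sigma=3$ shows that
\begin{equation}\label{top2}
\|Ju(t)\|_{[2k]}\lesssim bt^3.
\end{equation}

\subsection{The modified vector field}
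The remaining estimate rests on the following identity. We write $\cL=i\partial_t+\frac12\Delta-n$.

\begin{lemma}\label{lem:darboux}
Let $A(t,\cdot)$ be a real gradient field, let $\cL u=0$, and put $Y=Ju-itAu$. Then
\begin{equation}\label{darboux}
\cL Y+(\nabla A)Y=u\,(S+1)A+\tfrac{it}2\,u\,\nabla\big(2n-\nabla\cdot A-|A|^2\big),
\end{equation}
where $\nabla A$ is the real symmetric matrix $(\partial_lA_j)$.
\end{lemma}

\begin{proof}
Using $it\nabla u=Ju-xu$, we compute
\begin{align*}
\cL(itA_ju)&=-(A_j+t\partial_tA_j)u+\tfrac{it}2u\Delta A_j+it\nabla A_j\cdot\nabla u\\
&=-u\,(S+1)A_j+\tfrac{it}2u\Delta A_j+\nabla A_j\cdot(Y+itAu).
\end{align*}
As $A$ is a gradient, $\Delta A_j=\partial_j\nabla\cdot A$ and $\nabla A_j\cdot A=\frac12\partial_j|A|^2$. We subtract the result from $\cL J_ju=itu\,\partial_jn$.
\end{proof}

We choose $A$ as in \eqref{def-Y}, that is,
\[
A=\nabla\vp+B,\qquad B=-\nabla\Delta^{-1}(1-P_{lo})q,\qquad q=|\nabla\vp|^2,\qquad P_{lo}=P_{\le t^{-1/2}}.
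\]
Then \eqref{darboux} becomes
\begin{equation}\label{Yeq}
(i\partial_t+\tfrac12\Delta)Y=(n-\nabla^2\vp-\nabla B)Y+u\nabla S\vp+F,
\end{equation}
where
\[
F=u\,(S+1)B-\tfrac{it}2\,u\,\nabla\big(P_{lo}q+2\nabla\vp\cdot B+|B|^2\big).
\]

\begin{lemma}\label{lem:B}
For $1\le t\le T_*$ and $|\Gamma|\le k+5$,
\begin{gather}
\|\Gamma B\|_{L^2}+\|\Gamma(S+1)B\|_{L^2}+t\|\Gamma\nabla P_{lo}q\|_{L^2}\lesssim t^{-\frac14+5\alpha},\label{B1}\\
\|\Gamma B\|_{L^\infty}\lesssim t^{-1}L^3,\qquad\|\Gamma\nabla B\|_{L^2}\lesssim t^{-\frac12}.\label{B2}
\end{gather}
\end{lemma}

\begin{proof}
Consider symbols $m(t,\xi)$ that are supported in $|\xi|\geq t^{-1/2}$ and obey $|\partial_\xi^\beta m|\lesssim_\beta|\xi|^{-1-|\beta|}$, uniformly in $t\geq1$. The symbol defining $B$ is of this type. So are the symbols of its iterated commutators with $\partial_t$, $\Omega$, and $S$, since commutation with $S$ acts on a symbol by $t\partial_t-\xi\cdot\nabla_\xi$. Therefore $\Gamma B$ is a sum of such multipliers applied to functions $\Gamma'q$ with $|\Gamma'|\le|\Gamma|$. The same holds for $\Gamma(S+1)B$ if we also allow the functions $\Gamma'(S+2)q$. Note that
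\[
(S+2)q=2\nabla\vp\cdot\nabla S\vp.
\]

A factor $\Gamma'\nabla\vp$ is a combination of functions $Z\partial\vp$ with $|Z|\le|\Gamma'|+1$, and likewise with $S\vp$ in place of $\vp$. We apply \eqref{bern2} with $a=\frac14$ to $\Gamma'q$, and with $a=\frac12$ to $\Gamma'(S+2)q$. By \eqref{log} and \eqref{S2}, we obtain the volume bound
\[
\|P_{\le N}\Gamma'q\|_{L^2}+\|P_{\le N}\Gamma'(S+2)q\|_{L^2}\lesssim N^{\frac12}t^{-\frac12+5\alpha}\qquad(N>0).
\]
For the first two terms of \eqref{B1}, we multiply by $N^{-1}$ and sum over $N\gtrsim t^{-1/2}$. For the third, we take $N\sim t^{-1/2}$ and gain a factor $t^{-1/2}$ from the gradient. This proves \eqref{B1}.

Next, we split $\Gamma'q$ at $|x|=t/4$. The inner part is $O(t^{-3/2})$ pointwise, by \eqref{g2}. For the outer part we use \eqref{bern3} and \eqref{log} if $N\le1$, and \eqref{g2} if $N\geq1$. Thus
\[
\|P_N\Gamma'q\|_{L^\infty}\lesssim\min\{N,1\}\,t^{-1}L^2+t^{-\frac32}.
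\]
Multiplying by $N^{-1}$ and summing over $N\gtrsim t^{-1/2}$ gives the first bound in \eqref{B2}. The second follows from Plancherel, because the $L^4$ estimate in \eqref{g2} gives $\|\Gamma'q\|_{L^2}\lesssim t^{-1/2}$.
\end{proof}

\subsection{The weighted norm of order $k$}
By \eqref{Gu} and \eqref{log}, for $|\Gamma_1|,|\Gamma_2|\le k+5$ we have
\begin{equation}\label{uphi}
\|\Gamma_1u\,\Gamma_2\nabla\vp\|_{L^2}\lesssim\delta t^{-\frac34}\||x|^{-\frac14}\Gamma_2\nabla\vp\|_{L^2}\lesssim\delta t^{-1+\frac34\alpha}L.
\end{equation}
Combining this with \eqref{B2} and the $L^2$ bound in Lemma~\ref{lem:sharp}, we obtain
\begin{equation}\label{diff}
\|Ju-Y\|_{[k+2]}=t\|Au\|_{[k+2]}\lesssim\delta t^{\frac78\alpha}\le bt^\alpha\qquad(t\geq T_0).
\end{equation}
It therefore suffices to estimate $Y$. We first bound the two source terms in \eqref{Yeq}, with $|\Gamma|\le k$.

By \eqref{uphi} and \eqref{B2}, the part of $\Gamma F$ that contains $\nabla\vp\cdot B$ is $O(\delta t^{-1+3\alpha/4}L^4)$ in $L^2$. For the other parts, we use $|\Gamma_1u|\lesssim\delta t^{-1+2\alpha}$ and Lemma~\ref{lem:B} to get the bound $\delta t^{-5/4+7\alpha}L^3$. Hence
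\begin{equation}\label{Fest}
\|\Gamma F(t)\|_{L^2}\lesssim\delta t^{-1+\frac78\alpha}.
\end{equation}

For the term $u\nabla S\vp$ we need a sharper estimate than \eqref{S2}. We apply Lemma~\ref{lem:local} to $\psi=\nabla^jZS\vp^1$, with $j=0,1$ and $|Z|\le k$. By \eqref{S1}, each term of the source is a product of two factors. The factor containing $u$ alone has order at most $k+2$, and so is $O(\delta t^{-1}\omega)$. The other is bounded in $L^2$ by a multiple of $\|(1-\Delta)Ju\|_{[k]}\lesssim\delta t^\alpha$. Now $\Gamma\nabla S\vp^1$ is a combination of components of such $\partial\psi$, even when $\Gamma$ contains $\partial_t$. Recalling \eqref{S0}, we conclude that
\begin{equation}\label{Sest}
\|\Gamma\nabla S\vp\|_{E_T}\lesssim1+\delta^2T^\alpha.
\end{equation}

Let $w=(\Gamma Y)_{|\Gamma|\le k}$ and $G=(\Gamma(u\nabla S\vp+F))_{|\Gamma|\le k}$. By \eqref{Yeq}, $w$ solves a triangular system with source $G$. Its diagonal blocks equal the real symmetric matrix $n-\nabla^2\vp-\nabla B$. All of its coefficients are admissible: those coming from $n$ and $\nabla^2\vp$ are of type $V_1$ by \eqref{g1}, and those coming from $\nabla B$ are of type $V_2$ by \eqref{B2}. By \eqref{Gu}, \eqref{Fest}, and \eqref{Sest}, for $T,t\geq T_0$ we have
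\[
\|G\|_{L^1(I_T;L^2)}\lesssim\delta(1+\delta^2T^\alpha)+\delta T^{\frac78\alpha}\lesssim bT^\alpha,\qquad\|G(t)\|_{L^2}\lesssim\delta t^{-1+3\alpha}\lesssim b.
\]
Also $\|w(T_0)\|_{L^2}\le C_0\eps$, by \eqref{short}, the equations for $u$ and $Ju$, and the $L^\infty$ bounds for $\Gamma A$.

Lemma~\ref{lem:tri} now gives $\|w(t)\|_{L^2}\lesssim bt^\alpha$. Solving \eqref{Yeq} for $\Delta Y$ and using \eqref{diff}, we arrive at
\[
\|(1-\Delta)Ju(t)\|_{[k]}\lesssim\|w(t)\|_{L^2}+\|G(t)\|_{L^2}+bt^\alpha\lesssim bt^\alpha.
\]
Together with \eqref{short}, \eqref{top1}, and \eqref{top2}, this proves Proposition~\ref{prop:X}.

\section{Small traveling waves}\label{sec:tw}

We prove Theorem~\ref{thm:tw} by Weinstein's variational method \cite{Weinstein}, which was applied to a similar nonlocal problem in \cite{PSSW}. The point is that the mass of the resulting wave tends to zero at the speed of sound.

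Let $0<c<1$ and $\sigma=\sqrt{1-c^2}$. Let $\cR_c$ be the multiplier with symbol
\[
m_c(\xi)=\frac{|\xi|^2}{|\xi|^2-c^2\xi_1^2}\in[1,\sigma^{-2}].
\]
For real $U\in H^1$, define
\[
P(U)=\int U^2\,\cR_c(U^2)\,dx,\qquad K_c=\sup_{U\neq0}\frac{P(U)}{\|U\|_{L^2}^2\|\nabla U\|_{L^2}^2}.
\]
The supremum is finite by the Gagliardo--Nirenberg inequality.

\begin{lemma}\label{lem:var}
We have $K_c\gtrsim\sigma^{-1}$, and $K_c$ is attained by some $U$ with $\|U\|_{L^2}=\|\nabla U\|_{L^2}=1$.
\end{lemma}

\begin{proof}
For $U=e^{-x_1^2-\sigma^2x_2^2}$, the denominator is $O(\sigma^{-2})$. Since $m_c(\xi_1,\sigma\xi_2)\geq\sigma^{-2}\xi_1^2/|\xi|^2$, we have $P(U)\gtrsim\sigma^{-3}$. This proves the lower bound.

The quotient is invariant under dilations and scalar multiplication, so there is a maximizing sequence with $\|U_j\|_{L^2}=\|\nabla U_j\|_{L^2}=1$. As $\|U_j\|_{L^4}^4\geq\sigma^2P(U_j)$, its $L^4$ norms are bounded below. By Lieb's translation lemma \cite{Lieb}, a subsequence of translates converges weakly in $H^1$ to some $U\neq0$.

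Put $R_j=U_j-U$. By Rellich's theorem, $UR_j\to0$ strongly and $R_j^2\to0$ weakly in $L^2$. Therefore $P(U_j)=P(U)+P(R_j)+o(1)$. With $a_1=\|U\|_{L^2}^2$ and $a_2=\|\nabla U\|_{L^2}^2$, it follows that
\[
K_c\le K_c\big(a_1a_2+(1-a_1)(1-a_2)\big).
\]
Since $a_1,a_2\in(0,1]$, this forces $a_1=a_2=1$. Thus the convergence is strong and $U$ is a maximizer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tw}]
Let $Q=K_c^{-1/2}U$, with $U$ as in Lemma~\ref{lem:var}. Then $\|Q\|_{L^2}^2\lesssim\sigma$, and the Euler--Lagrange equation reads
\[
-\tfrac12\Delta Q+\tfrac12Q=\cR_c(Q^2)\,Q.
\]
The right-hand side belongs to $L^2$, so $Q\in H^2$. By induction, $Q\in H^j$ for all $j$. For $\lambda>0$ let $Q_\lambda(x)=\lambda Q(\lambda x)$. Direct substitution shows that
\[
u=e^{i(cx_1-c^2t/2+\lambda^2t/2)}Q_\lambda(x_1-ct,x_2),\qquad n=-\cR_c(Q_\lambda^2)(x_1-ct,x_2)
\]
solves \eqref{zak} with $v_0=(-cn_0,0)$. For fixed $c$, as $\lambda\to0$ we have
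\[
\|n_0\|_{H^s}\to0,\qquad\|u_0\|_{H^s}\to\jp c^s\|Q\|_{L^2}\lesssim_s\sigma^{\frac12}.
\]
We choose first $c$ close to one, and then $\lambda$ small. Finally, the mass of $u$ in a disc moving with velocity $(c,0)$ is constant, whereas for a free $L^2$ wave it tends to zero. Hence $u$ does not scatter.
\end{proof}

\appendix
\section{A trace estimate on cones}\label{app}

Here we prove the estimate that was used in Lemma~\ref{lem:smooth}. It is important for Section~\ref{sec:X} that it loses no derivatives, angular or otherwise.

\begin{lemma}\label{lem:trace}
For $T\geq1$, $|y|\le T/2$, and Schwartz $h$,
\[
\int_T^{2T}\Big(\int_{|x|=t+y}|e^{it\Delta/2}h|^2\,d\sigma\Big)^2dt\lesssim\|h\|_{L^2}^4.
\]
\end{lemma}

\begin{proof}
We first recall a classical bound for Bessel functions of integer order $\nu\geq0$:
\begin{equation}\label{bessel}
|\mathcal J_\nu(s)|\lesssim s^{-\frac12}d^{-\frac14},\qquad d=|1-\nu/s|,\quad s>0.
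\end{equation}
To verify it, write $\pi\mathcal J_\nu(s)=\Re\int_0^\pi e^{i\psi}d\theta$ with $\psi=s\sin\theta-\nu\theta$. The function $\psi'$ is monotone, and on the interval where $|\psi'|<sd/2$ we have $|\psi''|\geq sd^{1/2}/2$. Van der Corput's lemma gives the bound $(sd)^{-1}+s^{-1/2}d^{-1/4}$, which suffices when $d\geq s^{-2/3}$. Since $|\psi''|+|\psi'''|\geq s$, it also gives the bound $s^{-1/3}$, which suffices otherwise.

By orthogonality on circles and Minkowski's inequality, it is enough to prove the lemma for a single angular mode $e^{\pm i\nu\theta}$, uniformly in $\nu$. On this mode, the kernel of $e^{i\tau\Delta/2}$ with respect to $r'dr'$ has modulus $|\tau|^{-1}|\mathcal J_\nu(rr'/|\tau|)|$. By the $TT^*$ argument, it suffices to show that the kernel
\[
K(t,t')=\frac{(rr')^{\frac12}}{|t-t'|}\Big|\mathcal J_\nu\Big(\frac{rr'}{|t-t'|}\Big)\Big|,\qquad r=t+y,\quad r'=t'+y,
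\]
defines a bounded operator from $L^{4/3}([T,2T])$ to $L^4([T,2T])$. (To justify the traces, one may first insert a smooth frequency cutoff. For fixed $\nu$ and $T$, the truncated kernels are uniformly $O(|t-t'|^{-1/2})$ by van der Corput's lemma, so dominated convergence applies.)

Put $\lambda=|t-t'|/(rr')=|r^{-1}-(r')^{-1}|$. By \eqref{bessel},
\[
K(t,t')\lesssim|t-t'|^{-\frac12}+K_1(t,t'),\qquad K_1=|t-t'|^{-\frac12}|1-\nu\lambda|^{-\frac14}\mathbf 1_{\{1/2\le\nu\lambda\le2\}}.
\]
The first term is handled by the Hardy--Littlewood--Sobolev inequality. For fixed $t'$, the function $\lambda$ is monotone on each side of $t=t'$, with $|\partial_t\lambda|\sim T^{-2}$ and $\lambda\sim T^{-2}|t-t'|$. Changing variables to $z=\nu\lambda$, we get
\[
\int_T^{2T}K_1(t,t')^2\,dt\lesssim\int_{1/2}^2|1-z|^{-\frac12}\,\frac{dz}z\lesssim1.
\]
As $K_1$ is symmetric, Young's inequality for integral operators shows that it too maps $L^{4/3}$ to $L^4$.
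\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} H. Added and S. Added, \emph{Existence globale de solutions fortes pour les \'equations de la turbulence de Langmuir en dimension 2}, C. R. Acad. Sci. Paris S\'er. I \textbf{299} (1984).

\bibitem{AH} S. Agmon and L. H\"ormander, \emph{Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. \textbf{30} (1976).

\bibitem{BGHN} I. Bejenaru, Z. Guo, S. Herr, and K. Nakanishi, \emph{Well-posedness and scattering for the Zakharov system in four dimensions}, Anal. PDE \textbf{8} (2015).

\bibitem{BC} J. Bourgain and J. Colliander, \emph{On wellposedness of the Zakharov system}, Int. Math. Res. Not. (1996).

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001).

\bibitem{CGV} S. Cuccagna, V. Georgiev, and N. Visciglia, \emph{Decay and scattering of small solutions of pure power NLS in $\R$ with $p>3$ and with a potential}, Comm. Pure Appl. Math. \textbf{67} (2014).

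\bibitem{Dong} S. Dong, \emph{Asymptotic behavior of the solution to the Klein--Gordon--Zakharov model in dimension two}, Comm. Math. Phys. \textbf{384} (2021).

\bibitem{GMS} P. Germain, N. Masmoudi, and J. Shatah, \emph{Global solutions for 3D quadratic Schr\"odinger equations}, Int. Math. Res. Not. (2009).

\bibitem{GV} J. Ginibre and G. Velo, \emph{Scattering theory for the Zakharov system}, Hokkaido Math. J. \textbf{35} (2006).

\bibitem{GM} L. Glangetas and F. Merle, \emph{Existence of self-similar blow-up solutions for Zakharov equation in dimension two. Part I}, Comm. Math. Phys. \textbf{160} (1994).

\bibitem{GLNW} Z. Guo, S. Lee, K. Nakanishi, and C. Wang, \emph{Generalized Strichartz estimates and scattering for 3D Zakharov system}, Comm. Math. Phys. \textbf{331} (2014).

\bibitem{GN} Z. Guo and K. Nakanishi, \emph{Small energy scattering for the Zakharov system with radial symmetry}, Int. Math. Res. Not. (2014).

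\bibitem{HPS} Z. Hani, F. Pusateri, and J. Shatah, \emph{Scattering for the Zakharov system in 3 dimensions}, Comm. Math. Phys. \textbf{322} (2013).

\bibitem{HN} N. Hayashi and P. Naumkin, \emph{Asymptotics for large time of solutions to the nonlinear Schr\"odinger and Hartree equations}, Amer. J. Math. \textbf{120} (1998).

\bibitem{IT} M. Ifrim and D. Tataru, \emph{Global bounds for the cubic nonlinear Schr\"odinger equation (NLS) in one space dimension}, Nonlinearity \textbf{28} (2015).

\bibitem{Klainerman} S. Klainerman, \emph{Uniform decay estimates and the Lorentz invariance of the classical wave equation}, Comm. Pure Appl. Math. \textbf{38} (1985).

\bibitem{Lieb} E. H. Lieb, \emph{On the lowest eigenvalue of the Laplacian for the intersection of two domains}, Invent. Math. \textbf{74} (1983).

\bibitem{Liu} X. Liu, \emph{Almost global existence for quadratic Schr\"odinger equations in two dimensions}, arXiv:2610.34237.

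\bibitem{LS} J. L\"uhrmann and W. Schlag, \emph{Asymptotic stability of the sine-Gordon kink under odd perturbations}, Duke Math. J. \textbf{172} (2023).

\bibitem{MP} J. Murphy and F. Pusateri, \emph{Almost global existence for cubic nonlinear Schr\"odinger equations in one space dimension}, arXiv:1605.03247.

\bibitem{OT1} T. Ozawa and Y. Tsutsumi, \emph{Existence and smoothing effect of solutions for the Zakharov equations}, Publ. Res. Inst. Math. Sci. \textbf{28} (1992).

\bibitem{OT2} T. Ozawa and Y. Tsutsumi, \emph{Global existence and asymptotic behavior of solutions for the Zakharov equations in three space dimensions}, Adv. Math. Sci. Appl. \textbf{3} (1993/94).

\bibitem{PSSW} G. C. Papanicolaou, C. Sulem, P.-L. Sulem, and X. P. Wang, \emph{The focusing singularity of the Davey--Stewartson equations for gravity-capillary surface waves}, Phys. D \textbf{72} (1994).

\bibitem{Weinstein} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. \textbf{87} (1983).

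\bibitem{Zakharov} V. E. Zakharov, \emph{Collapse of Langmuir waves}, Sov. Phys. JETP \textbf{35} (1972).

\end{thebibliography}

\end{document}
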